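\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\sU}{\mathsf U}
\newcommand{\sN}{\mathsf N}
\newcommand{\g}{\mathfrak g}
\newcommand{\x}{\mathfrak x}
\newcommand{\Qb}{\overline{\Q}_p}
\newcommand{\Zb}{\overline{\Z}_p}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bs}{\backslash}
\newcommand{\ep}{\varepsilon}

\title[Theta lifts and central $L$-values of abelian surfaces]{Theta lifts to $U(3,3)$ and $U(4,4)$\\ and\\ central $L$-values of abelian surfaces}
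\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a modular abelian surface over $\Q$ without extra endomorphisms, attached to a Siegel cusp form $F$ of weight two, and let $g$ be the theta series of a ring class character. Under suitable hypotheses, we show that a central zero of the degree eight $L$-function $L(s,F\times g)$ produces a non-zero Selmer class. The proof compares Bessel periods with theta lifts from a definite unitary group along a Hida family. As an application, we prove that finiteness of the $2^\infty$-Selmer group implies $L(A,1)\neq0$ for a large class of genus two Jacobians, and we obtain the even parity case of Goldfeld's conjecture for their quadratic twists.
\end{abstract}

\maketitle

\section*{Introduction}

Let $A$ be an abelian variety over $\Q$ and $p$ a prime. The conjecture of Birch and Swinnerton-Dyer makes two predictions about the central value of $L(A,s)$:
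\begin{enumerate}
\item If $L(A,1)\ne0$, then $\Sel_{p^\infty}(A/\Q)$ is finite.
\item If $\Sel_{p^\infty}(A/\Q)$ is finite, then $L(A,1)\ne0$.
\end{enumerate}
The second statement, the rank zero $p$-converse, turns a descent into a non-vanishing theorem. We study it for abelian surfaces with $\mathrm{End}(A_{\overline\Q})=\Z$. Let $N$ be the conductor of such a surface and $V=V_p(A)\otimes\Qb$. We assume:
\begin{itemize}
\item[(A1)] $A$ is modular: $L(A,s+\frac12)$ is the spinor $L$-function of a genus two Siegel cusp form $F$ of weight two whose transfer to $GL(4)$ is cuspidal.
\item[(A2)] $A$ has good ordinary reduction at $p$, and the four Frobenius eigenvalues are distinct.
\item[(A3)] $A[p]$ is absolutely irreducible, and some element of $\mathrm{Gal}(\overline\Q/\Q(\mu_{p^\infty}))$ acts on it with four distinct eigenvalues.
\end{itemize}
Let $K$ be an imaginary quadratic field, $\chi$ a ring class character of $K$, and $g$ its theta series of weight one. Then $L(A/K,\chi,s+\frac12)$ is the degree eight $L$-function $L(s,F\times g)$. When $F$ and $g$ have the same weight, at least six, Saha~\cite{Sah} proved Deligne's reciprocity law for non-central critical values of this $L$-function, assuming that a Fourier coefficient of $F$ attached to an imaginary quadratic field is non-zero. We treat the central value in weight two, and an assumption of the same kind appears as (K2) below.
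\begin{itemize}
\item[(K1)] $p$ is inert in $K$, and the primes dividing $N$ split.
\item[(K2)] $L(A/K,\Lambda,1)\ne0$ for at least one ring class character $\Lambda$ of conductor prime to $p$.
\item[(K3)] The restriction map $H^1(K,\Q_p(2))\to H^1(K_p,\Q_p(2))$ is injective.
\end{itemize}
Condition (K3) does not involve $A$ and is expected to hold always. Our first result is the following.\bigskip

\textbf{Theorem~\ref{t:K}.} \emph{Let $p$ be any prime, and assume \textup{(A1)--(A3)} and \textup{(K1)--(K3)}. If $\chi$ is a ring class character of conductor prime to $p$ and $L(A/K,\chi,1)=0$, then $H^1_f(K,V\otimes\chi)\neq0$.}\bigskip

For $p=2$ we construct the field $K$. With the aid of Smith's theorem on Selmer groups in twist families~\cite{Smi}, we can then remove it from the statement. Write $A_d$ for the twist of $A$ by a fundamental discriminant $d$.\bigskip

\textbf{Theorem~\ref{t:main}.} \emph{Let $A$ be the Jacobian of $y^2=f(x)$, where $f\in\Q[x]$ is a quintic with Galois group $A_5$ or $S_5$. Assume \textup{(A1)}, and assume \textup{(A2)} for $p=2$. Let $d$ run over the fundamental discriminants prime to $2N$, ordered by $|d|$.
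\begin{enumerate}
\item If $\Sel_{2^\infty}(A/\Q)$ is finite, then $L(A,1)\neq0$.
\item $L(A_d,1)\ne0$ for $100\%$ of the $d$ for which $\dim\Sel_2(A_d/\Q)$ is even.
\item If some prime divides $N$ exactly once, then $L(A_d,1)\neq0$ for $100\%$ of the $d$ with root number $+1$, and so for exactly half of all $d$.
\end{enumerate}}\bigskip

If the curve itself has good ordinary reduction at $2$, then (A2) holds, because a Frobenius polynomial $(X^2\pm X+2)^2$ would give it eleven points over $\F_4$. If it also has good ordinary reduction at $3$ and surjective mod $3$ representation, then (A1) is a theorem of Boxer, Calegari, Gee and Pilloni~\cite[Theorem B]{BCGP2}. These conditions can be imposed by congruences at finitely many primes, so Theorem~\ref{t:main} applies to a positive proportion of quintics.

For elliptic curves, the rank zero converse at ordinary primes goes back to Rubin and to Skinner--Urban~\cite{SU2}. Proofs of the general case and of Goldfeld's conjecture have been announced in~\cite{OA1,OA2}; see also Burungale--Tian~\cite{BT1,BT2}. In higher rank, Skinner--Urban~\cite{SU1} and Bella\"iche--Chenevier~\cite{BC} construct Selmer classes from central zeros when the Hodge--Tate weights are distinct, which excludes abelian surfaces. For these, Loeffler--Zerbes~\cite{LZ} prove statement (1) under a smoothness hypothesis on the eigenvariety. We know of no earlier result on statement (2) for them. Parts (2) and (3) of Theorem~\ref{t:main} concern quadratic twists of a primitive $L$-function of degree four. The analytic theory reaches quadratic twists in degree three~\cite{BFH} and twists by general Dirichlet characters in degree four~\cite{RY}.

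The basic difficulty is that $V\oplus\Q_p\oplus\Q_p(1)$ has Hodge--Tate weights of multiplicity three, so that no holomorphic automorphic form is available to start Ribet's method. We therefore approximate $F$ by forms $F_j$ of large weight. The formula of Furusawa--Morimoto shows that the \emph{ratio} $L(\frac12,F_j\times\chi)/L(\frac12,F_j\times\Lambda)$ tends to zero $p$-adically. A ratio carries no period, so it can be moved to a definite unitary group in four variables. There it says that the theta lifts to $U(2,2)$ tend to zero. The first lift in the tower that does not tend to zero lives on $U(3,3)$ or $U(4,4)$. It is congruent to cusp forms, and their Galois representations give the Selmer class. Because we allow both cases, we need no non-vanishing theorem modulo $p$.

Several of these ideas have precedents. A theta lift whose constant term becomes small in a $p$-adic limit of weights, measured by the formulas of Rallis and Waldspurger, is also the mechanism of~\cite{OA1}, as explained in~\cite{BT2}. Bessel periods were studied $p$-adically by Hsieh--Yamana~\cite{HY}. Our freeness theorem uses Diamond's method~\cite{Dia}, which was applied to $GSp(4)$ in~\cite{Pil2,BCGP2}, in the characteristic zero form of Pan and Newton--Thorne~\cite{NT}. The construction of $K$ uses an argument of Ono--Skinner~\cite{OS}.

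We do not treat twists of root number $-1$, and for odd $p$ we do not remove the field $K$. Like the modularity theorems, our proofs use the endoscopic classification, whose published proofs assume the twisted weighted fundamental lemma.

The paper is arranged as follows. Section~\ref{s:setup} fixes the setting. Section~\ref{s:hida} shows that $F$ is a limit of classical eigenforms, and Section~\ref{s:bessel} proves that the ratio of $L$-values tends to zero. Section~\ref{s:theta} transfers this to theta lifts. Section~\ref{s:cusp} constructs the cusp forms and Section~\ref{s:selmer} the Selmer class. The main result is deduced in Section~\ref{s:main}.

\subsection*{Notation}
We write $\A$ for the adeles of $\Q$, $\A_f^p$ for the finite adeles away from $p$, and $\Q_S=\prod_{\ell\in S}\Q_\ell$. The standard character of $\Q\bs\A$ is $\psi$. The absolute Galois group of a field $E$ is $\Gamma_E$, and $\ep$ is the cyclotomic character. The Hecke algebra of a compact open subgroup $U$ is $\cH(U)$. We fix an isomorphism $\C\simeq\Qb$. \emph{Unless we say otherwise, norms and limits are $p$-adic.}

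\section{Preliminaries}\label{s:setup}

\subsection{Assumptions}
Until the end of Section~\ref{s:selmer} we assume (A1)--(A3) and (K1)--(K3), and we fix $\Lambda$ as in (K2). We also fix a ring class character $\chi$ of conductor prime to $p$ with
\begin{equation}\label{e:zero} L(A/K,\chi,1)=0.\end{equation}
Since $p$ is inert, \emph{both $\chi$ and $\Lambda$ are trivial at $p$ and at $\infty$}. Inverting $\chi$ changes neither the $L$-function nor the dimension of the Selmer group. Let $S$ be the set of primes other than $p$ that divide $2N$, the discriminant of $K$, or the conductor of $\chi$ or $\Lambda$. Levels are hyperspecial outside $S$ unless specified.

By Serre~\cite{Ser2}, the image of $\Gamma_\Q$ in $GSp(V_p(A))$ is open. For $\ell\neq p$ let $\phi_\ell$ be the Weil--Deligne representation of $V$, and $t_\ell$ the rank of its monodromy operator. It is pure, and its Jordan blocks have size at most two. At $p$, let $V^+\subset V$ be the plane on which inertia acts by $\ep$.

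Let $\pi$ be the cuspidal representation of $PGSp(4,\A)$, in the packet given by (A1), that is holomorphic of weight two at infinity and generic at all finite places. The parameter of $\pi_\ell$ agrees with $\phi_\ell$ up to semisimplification~\cite[\S2.7]{BCGP1}. Both parameters are generic, so they are equal. In particular $\pi$ is tempered.

\subsection{Facts about automorphic representations}\label{s:facts}
We use the following results.
\begin{enumerate}
\item A discrete automorphic representation of $PGSp(4)$ or $U(r,r)$ has a parameter $\boxplus\,\Pi_i[m_i]$. If the parameter is generic (all $m_i=1$), the local components lie in the corresponding $L$-packets. If it is a single cuspidal representation, every member of the global packet occurs exactly once, and this also holds for definite unitary groups~\cite{Art,GT,Mok,CZ}.
\item Regular algebraic, polarizable, cuspidal representations of $GL(n)$ are tempered. They have Galois representations satisfying local-global compatibility at every finite place~\cite{Car}. We normalize these to have weight $-1$.
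\item The semisimplified parameter of an irreducible representation of a general linear or unitary group over $\Q_\ell$ depends only on its cuspidal support~\cite{Moe}.
\end{enumerate}

\subsection{Limits}
Fix a non-principal ultrafilter on the positive integers $j$. Limits, and the words ``almost all $j$'', refer to it. Given normed $\Qb$-spaces $Y_j$, let $\lim Y_j$ be the space of bounded sequences modulo the \emph{null} sequences, those tending to $0$. It is a vector space over the algebraically closed field $\Omega=\lim\Qb$. If every $Y_j$ has dimension $n$, then so does $\lim Y_j$. When the $Y_j$ are smooth representations with invariant norms, we only allow sequences fixed by an open subgroup independent of $j$.

A \emph{rational expression} in a Hecke algebra is an expression built from fixed elements by sums, products and inverses. We call it \emph{regular} if the inverses exist on every tempered representation. Suppose that Hecke modules of fixed dimension converge to a module whose constituents are tempered. Then the values of a regular expression converge too.

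\section{Hida families through weight two}\label{s:hida}

\subsection{Hida theory}
We write weights as $(k_1,k_2)=(a+b+3,\,a-b+3)$, so that weight two is $(a,b)=(-1,0)$. The Fourier coefficients $a(T,g)$ of a form of this weight, for $g\in GSp(4,\A_f^p)$, are homogeneous polynomials of degree $2b$ in $(\xi_1,\xi_2)$. Let $\cO$ be the ring of integers of a large finite extension of $\Q_p$. Let $\I\simeq\cO[[X_1,X_2]]$ be the Iwasawa algebra of the component of the space of weights $(a,b)$ that contains $(-1,0)$.

\begin{theorem}[Hida; see \cite{Pil1,BP} and {\cite[\S7]{BCGP2}}]\label{t:hida}
For a neat level $U$ away from $p$ there is a finite free $\I$-module $M(U)$, with an action of the Hecke operators away from $p$ and of the two normalized operators at $p$, such that:
\begin{enumerate}
\item For each weight $\kappa:\I\to\Qb$, the space $\Hom_\I(M(U),\kappa)$ contains the ordinary cusp forms of weight $\kappa$ and Iwahori level at $p$. It consists of them if $b$ and $a-b$ are large.
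\item The highest weight coefficients $a(T,g)(1,0)$ are given by elements of $M(U)$.
\item If $U_0$ is Iwahori at some primes and $U_1$ is the kernel of a map from $U_0$ onto a quotient $\Delta$ of the finite tori at these primes, with $\Delta$ a $p$-group, then $M(U_1)$ is free over $\I[\Delta]$ with coinvariants $M(U_0)$.
\end{enumerate}
\end{theorem}

Fix a neat $U\subset GSp(4,\Q_S)$ with $\pi_S^U\neq0$. An ordering of the two unit Frobenius eigenvalues singles out a line of Iwahori-fixed vectors in $\pi_p$, which we call the \emph{ordinary vector}. Let $M$ be the localization of $M(U)$ at the resulting maximal ideal. Let $\T\subset\mathrm{End}_\I(M)$ be generated by the Hecke operators outside $S$, including those at $p$. Then $\pi$ defines a homomorphism $\T\to\cO$, with kernel $\x$ say.

\subsection{A freeness theorem}

\begin{theorem}\label{t:free} $M_\x$ is a free $\T_\x$-module.\end{theorem}

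\begin{proof}
Let $\g=\mathfrak{sp}(V)$, and let $\g_m$ be its natural $\cO$-lattice modulo $p^m$. In this proof, ``bounded'' means bounded independently of $m$ and $n$.

\emph{The auxiliary primes.} Let $s$ be the dimension of the space $\mathcal C$ of classes in $H^1(\Q,\g(1))$ unramified outside $S\cup\{p\}$. Let $\Gamma'$ be the kernel of $\Gamma_\Q$ acting on $V$. The image of $\Gamma_\Q$ contains homotheties acting non-trivially on $\g(1)$, so a non-zero $c\in\mathcal C$ is non-zero on $\Gamma'$. As $\g$ is irreducible, $c(\Gamma')$ spans $\g$. If $\sigma$ is the element in (A3), then $(\sigma-1)\g\ne\g$, and hence $c(\tau\sigma)\notin(\sigma-1)\g$ for some $\tau\in\Gamma'$. So there are $\sigma_1,\dots,\sigma_s\in\Gamma'\sigma$ for which evaluation gives an injection
\begin{equation}\label{e:inj}\mathcal C\hookrightarrow\textstyle\bigoplus_i\g/(\sigma_i-1)\g.\end{equation}
For each $n$, choose a set $Q_n$ of $s$ primes whose Frobenius elements agree with the $\sigma_i$ on $A[p^n]$, on $\mu_{p^n}$, and on a fixed basis of cocycles modulo $p^n$.

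\emph{The modules.} Let $U_0$ be Iwahori at $Q_n$, and let $\Delta_n\simeq(\Z/p^n)^{2s}$ be a quotient of the finite tori modulo the center. Let $M_n$ be the summand of $M(U_1)$ cut out by our maximal ideal and by an ordering of the Frobenius eigenvalues modulo $p$ at each $q\in Q_n$. It is free over $\I[\Delta_n]$, and its coinvariants are $M$. The usual proof of the last assertion is valid for $p=2$. Indeed, at a classical point the parameter at $q$ is a sum of residually distinct characters, so the ranks agree. Modulo $p$, the Iwahori--Hecke algebra is the group algebra of the extended affine Weyl group. A spherical vector is Weyl invariant, so its components for the various orderings vanish together. Projection to one ordering is therefore injective modulo $p$.

Let $\T_n\subset\mathrm{End}(M_n)$ be generated over $\I[\Delta_n]$ by the operators outside $S\cup Q_n$. It is reduced, its classical points are dense, and it surjects onto $\T$. By (A3) it carries a representation $\rho_n:\Gamma_\Q\to GSp(4,\T_n)$, whose multiplier is $\ep$ times a character of bounded order. The action of $\Delta_n$ is read off from inertia at $Q_n$. The weight and the operators at $p$ are encoded by characters $\psi_1,\psi_2:\Gamma_{\Q_p}\to\T_n^\times$. At classical points these are the graded pieces of a stable isotropic flag. Since $\#Q_n=s$, the rings $\T_n$ have a bounded number of generators.

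\emph{The cotangent spaces.} Let $\x_n\subset\T_n$ be the preimage of $\x$. We claim that there is a constant $C$ with
\begin{equation}\label{e:cot}\#\Hom(\x_n/\x_n^2,\cO/p^m)\le C\cdot\#(\cO/p^m)^{2+2s}\qquad(m\le n).\end{equation}
An element on the left gives a first order deformation of $V_p(A)$, and so, after multiplication by a constant, a class in $H^1(\Q,\g_m)$. This map has bounded kernel. Indeed, the four characters of $V|_{\Gamma_{\Q_p}}$ are distinct by (A2), so the derivatives of $\psi_1,\psi_2$ are determined by the derivative of the trace, up to bounded torsion.

Consider the condition at $p$. Over the space of framed local deformations together with a pair of characters, the stable isotropic flags with these graded pieces form a proper scheme. Its fibre at our point is a reduced point, again by (A2). So it is a closed subscheme near that point, and the tangent vectors to its image lie in $H^1(\Q_p,\mathfrak b)$, where $\mathfrak b\subset\g$ is the stabilizer of the flag. This image does not depend on $n$, and $\mathrm{Spec}\,\T_n$ maps into it. Hence a bounded multiple of our class comes locally from a lattice in $H^1(\Q_p,\mathfrak b)$.

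We now count such classes by the Greenberg--Wiles formula, measuring sizes as powers of $\#(\cO/p^m)$ and ignoring bounded factors. By the Weil bounds no root of $\mathfrak b$ gives the character $\ep$, so $H^2(\Q_p,\mathfrak b)=0$, and $p$ contributes at most $\dim\mathfrak b=6$. The real place contributes $-4$. A prime $\ell\in S$, where we impose no condition, contributes $\dim H^0(\Q_\ell,\g(1))$, which is $0$ by purity. Each prime of $Q_n$ contributes $2$. The dual Selmer group is bounded by~\eqref{e:inj}. This proves~\eqref{e:cot}.

\emph{Patching.} The usual passage to the limit gives a complete Noetherian local algebra $R_\infty$ over $S_\infty=\I[[\Z_p^{2s}]]$, a surjection $R_\infty\to\T$, and a finite $R_\infty$-module $M_\infty$ that is finite free over $S_\infty$. We have $M_\infty/\mathfrak aM_\infty=M$, where $\mathfrak a$ is the augmentation ideal. Localize at the preimage of $\x$, which inverts $p$. By~\eqref{e:cot} the ring has embedding dimension at most $2+2s$, while the module has depth at least $2+2s$. So the ring is regular and, by Auslander--Buchsbaum, the module is free. Dividing by $\mathfrak a$ proves the theorem.
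\end{proof}

\subsection{The approximating forms}\label{s:approx}
Put $b_j=(p-1)p^j$ and $a_j=2b_j-1$. These weights tend to $(-1,0)$. Since $\T$ is finite and torsion free over the regular ring $\I$, there are points of $\T$ above them that tend to $\x$. Let $X_j$ be the corresponding spaces of eigenforms, and $X$ the space of $p$-adic eigenforms at $\x$. Then $X\supset\pi_S^U$.

By Theorem~\ref{t:free}, we can identify all these spaces with one vector space in such a way that the action of $\cH(U)$ on $X_j$ tends to its action on $X$. Moreover, \emph{every $F\in\pi_S^U$ is a limit of forms $F_j\in X_j$}. The coefficients $a(T,g)(1,0)$ of $F_j$ are uniformly bounded and tend to those of $F$.

For large $j$, the forms in $X_j$ are classical with trivial central character. Their parameter is a cuspidal representation $\Pi_j$ of $GL(4,\A)$, unramified and ordinary at $p$. Its Galois representation $\rho_j$ tends to $V$. Hence $\rho_j|_{\Gamma_K}$ is irreducible and the base change $\Pi_{j,K}$ is cuspidal.

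\begin{lemma}\label{l:local}
Let $\ell\in S$. For almost all $j$, the parameter of $\Pi_{j,\ell}$ is obtained from $\phi_\ell$ by twisting its indecomposable summands by unramified characters that tend to $1$.
\end{lemma}

\begin{proof}
The level is fixed, so the parameters lie in finitely many families of unramified twists, and almost all lie in one. The Frobenius eigenvalues converge, so the parameters tend to a member $\phi'$ of this family. It has the same semisimplification as $\phi_\ell$, with weights $0,-1,-2$ of multiplicities $t_\ell,4-2t_\ell,t_\ell$. Since $\rho_j\to V$ and rank can only drop in a limit, the monodromy of $\phi'$ has rank at least $t_\ell$. So $\phi'$ is pure, and $\phi'\simeq\phi_\ell$.
\end{proof}

The sum of the members of a tempered $L$-packet is a sum of representations induced from discrete series. Its character is a regular function of the unramified twists, and so it converges as $j\to\infty$. In particular, \emph{all constituents of $X$ are tempered}.

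\section{Bessel periods}\label{s:bessel}

\subsection{The formula of Furusawa and Morimoto}
Let $T_0$ be the matrix of the norm form of $\cO_K$, and $\sN$ the unipotent radical of the Siegel parabolic. The group $K^\times$ embeds in the Levi subgroup and fixes the character $\psi_0(n)=\psi(\tr\,T_0n)$ of $\sN$. For a ring class character $\lambda$ put
$$B_\lambda(F)=\int_{\A^\times K^\times\bs\A_K^\times}\int_{\sN(\Q)\bs\sN(\A)}F(nt)\lambda^{-1}(t)\psi_0^{-1}(n)\,dn\,dt.$$
Let $\alpha_{\lambda,v}$ be the analogous local integral of a matrix coefficient. At a finite place, the integral over $\sN$ is taken over a sufficiently large compact subgroup.

\begin{theorem}[{\cite[Theorem 1.2, Corollary 1.1]{FM}}]\label{t:FM}
Let $\pi'$ be a tempered cuspidal representation of $PGSp(4,\A)$. There is a constant $C\ne0$, independent of $\lambda$, such that for decomposable $F\in\pi'$
$$B_\lambda(F)\overline{B_\lambda(F)}=C\,L(\tfrac12,\pi'\times\lambda)\prod_v\alpha^\natural_{\lambda,v}(F_v,F_v).$$
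Here $\alpha^\natural_{\lambda,v}$ is $\alpha_{\lambda,v}$ normalized by local $L$-factors so as to be $1$ on unramified data. It is non-zero if and only if $\pi'_v$ has a $\lambda_v$-Bessel functional.
\end{theorem}

The local functionals exist for $\pi$ and every $\lambda$. At split primes this is because $\pi_\ell$ is generic, and at the other primes because $\pi_\ell$ is an irreducible principal series~\cite{RS}. For the real place see~\cite{PS}. Therefore, on $\pi$,
\begin{equation}\label{e:B}B_\chi=0,\qquad B_\Lambda\ne0,\qquad B_{\Lambda^{-1}}\neq0.\end{equation}

Let $L_j(\lambda)$ be the value at $\frac12$ of $L(s,\Pi_{j,K}\otimes\lambda)$, with the factors at $S\cup\{p,\infty\}$ removed. Polarize Theorem~\ref{t:FM}, and make the conjugated form holomorphic by translating it by $\mathrm{diag}(1,1,-1,-1)$. Only one member of a packet has a Bessel functional. So there is a bilinear pairing on $X_j$, and there are operators $A_\lambda$ on $X_j$ representing $\prod_{\ell\in S}\alpha_{\lambda,\ell}$, such that
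\begin{equation}\label{e:bil}B_\lambda(F)B_{\lambda^{-1}}(F')=L_j(\lambda)\,\langle A_\lambda F,F'\rangle\qquad(\lambda=\chi,\Lambda).\end{equation}
The factors at $p$ and $\infty$ are the same for the two characters, and we have absorbed them into the pairing. The adjoint of $A_\lambda$ is $A_{\lambda^{-1}}$. If $U$ is a principal congruence subgroup, the adjoint of $h\in\cH(U)$ is an element $h^*\in\cH(U)$ independent of $j$.

\subsection{The local integral for primes in $S$}

\begin{lemma}\label{l:A}
For given $U$, the operator $A_\lambda$ is given on $U$-fixed vectors by a regular rational expression in $\cH(U')$, for some $U'\subset U$.
\end{lemma}

\begin{proof}
Fix $\ell\in S$ and put $\sN_m=\sN(\ell^{-m}\Z_\ell)$. For $t\in K_\ell^\times$, the function $n\mapsto\langle ntF,F'\rangle$ is invariant under conjugation by the Levi elements of $U\cap tUt^{-1}$. If $m$ is large, independently of $t$, the orbit of $T_0$ under these elements contains $T_0+(\sN_m\cdot t\sN_mt^{-1})^\perp$. This is clear when $K_\ell^\times/\Q_\ell^\times$ is compact. When $\ell$ splits, write $T_0$ as the form $xy$ and consider the forms $u(x+\beta y)(\gamma x+y)$. It follows that the integral over $\sN$ may be taken over $\sN_m\cdot t\sN_mt^{-1}$.

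Let $e$ be the product of the idempotents attached to $(\sN_m,\psi_0)$ and to $\lambda$ on the maximal compact subgroup of $K_\ell^\times/\Q_\ell^\times$. If $\ell$ does not split, the integral is a constant times $\langle eF,F'\rangle$. If $\ell$ splits and $t=(\ell,1)$, it is a constant times
$$\sum_{k\in\Z}\ell^{|k|}\lambda(t)^{-k}\langle e\,t^keF,F'\rangle .$$
Take $U'$ small, with an Iwahori factorization, and put $h_\pm=e_{U'}t^{\pm1}e_{U'}$. Then $e_{U'}t^{\pm k}e_{U'}=h_\pm^k$ for $k\ge1$. So the sum is the matrix coefficient of
$$e\big[(1-\ell\lambda(t)^{-1}h_+)^{-1}+(1-\ell\lambda(t)h_-)^{-1}-1\big]e .$$
The element $t$ is conjugate to $\mathrm{diag}(\ell,\ell,1,1)$. On a tempered representation the eigenvalues of $h_\pm$ therefore have complex absolute value at most $\ell^{-3/2}$, and the inverses exist.
\end{proof}

\subsection{The place $p$}

\begin{lemma}\label{l:test} The Bessel functional of $\pi_p$ is non-zero on the ordinary vector.\end{lemma}

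\begin{proof}
Realize $\pi_p$ as a principal series for the Borel subgroup $B=TN_B$. For a suitable inducing character, the ordinary vector is the Iwahori-fixed function supported on $Bw_0N_B(\Z_p)$. The Bessel functional is $f\mapsto\iint f(w_0tn)\psi_0^{-1}(n)\,dn\,dt$, where $t$ runs over $\cO_{K,p}^\times$~\cite{BFF}. For our function the integrand vanishes unless $n\in\sN(\Z_p)$. It takes only the values $0$ and $1$, and it is $1$ near the identity.
\end{proof}

For $F$ of weight $(a,b)$ and fixed level, $B_\lambda(F)$ is, up to a constant independent of $\lambda$, a finite sum
$$\sum_i\lambda^{-1}(t_i)\,\mathfrak l\big(a(T_0,t_i)\big).$$
The ideles $t_i$ may be taken trivial at $p$. The $K^\times$-invariant functional $\mathfrak l$ sends $(c_1\xi_1+c_2\xi_2)^{2b}$ to $Q(c_1,c_2)^b$, where $Q$ is equivalent to the norm form. We normalize $B_\lambda$ to equal this sum.

\begin{lemma}\label{l:cont} If $F_j\in X_j$ tends to $F\in\pi_S^U$, then $B_\lambda(F_j)\to B_\lambda(F)$.\end{lemma}

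\begin{proof}
Apply the $n$-th power of the Klingen operator at $p$ to $F_j$. Its eigenvalue is a unit. This writes $a(T,g)(\xi_1,\xi_2)$ as a combination, with integral coefficients, of polynomials $a(T',g')(\xi_1+u\xi_2,p^n\xi_2)$ with $u\in\Z$. Let $n\to\infty$. We find that $a(T,g)$ is a limit of combinations of the polynomials $(\xi_1+u\xi_2)^{2b_j}$, with coefficients bounded independently of $j$. On such a polynomial, $\mathfrak l$ and evaluation at $(1,0)$ differ by $Q(1,u)^{b_j}-1$. Since $p$ is inert, $Q(1,u)$ is a unit, so the difference is divisible by $p^j$. The values at $(1,0)$ converge by Subsection~\ref{s:approx}.
\end{proof}

\subsection{The ratio of central values}

\begin{proposition}\label{p:ratio}
If the level in Section~\ref{s:hida} is small enough, then $L_j(\Lambda)\neq0$ for almost all $j$, and $L_j(\chi)/L_j(\Lambda)\to0$.
\end{proposition}

\begin{proof}
By~\eqref{e:B}, Lemma~\ref{l:test} and the uniqueness of Bessel functionals, we can choose $U$ so that $A_\chi$, $B_\Lambda$ and $B_{\Lambda^{-1}}$ are all non-zero on $\pi_S^U$. This is a simple $\cH(U)$-module. So there are $F,F'\in\pi_S^U$ and $h\in\cH(U)$ with
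$B_\Lambda(hA_\chi F)B_{\Lambda^{-1}}(F')\ne0$.

Apply Section~\ref{s:hida} at the level $U'$ of Lemma~\ref{l:A}, and choose $U$-fixed forms $F_j\to F$ and $F_j'\to F'$. By~\eqref{e:bil},
$$L_j(\chi)\cdot B_\Lambda(hA_\chi F_j)\,B_{\Lambda^{-1}}(F'_j)=L_j(\Lambda)\cdot B_\chi(F_j)\,B_{\chi^{-1}}(h^*A_{\Lambda^{-1}}F'_j),$$
since both sides equal $L_j(\chi)L_j(\Lambda)\langle A_\Lambda hA_\chi F_j,F_j'\rangle$. All four periods converge by Lemmas~\ref{l:A} and~\ref{l:cont}. The product of periods on the left has a non-zero limit, so $L_j(\Lambda)\neq0$ by~\eqref{e:bil}. The product on the right tends to $0$ by~\eqref{e:B}.
\end{proof}

\section{Theta lifts from a definite unitary group}\label{s:theta}

\subsection{Definitions}
Write $(a,b)=(a_j,b_j)$. For a $K$-vector space $Y$, let $\cP(Y)$ be the space of complex polynomial functions $P$ on the $\Q$-vector space $Y^2$ such that
$$P(y\beta)=N_{K/\Q}(\beta_{11})^a\,N_{K/\Q}(\beta_{22})^b\,P(y)\qquad\text{for upper triangular }\beta\in GL_2(K).$$
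Let $W=K^4$ with the standard positive definite Hermitian form, and $H=U(W)$. The space $W$ is split at every finite place. The pluriharmonic elements of $\cP(W)$ form the irreducible representation of $H(\R)$ of highest weight $(a,b,-b,-a)$~\cite{KV}. An automorphic form on $H$ of this weight is a function $\eta$ from $H(\A_f)$ to these polynomials, with $\eta(\gamma h)(y)=\eta(h)(\gamma^{-1}y)$ for $\gamma\in H(\Q)$. Its norm is the supremum of $|\eta(h)(y)|$ over all $h$ and all $\Zb$-points $y$ of $(h_p\cO_{K,p}^4)^2$. Let $\tau_j^\pm$ be the space of forms that are spherical outside $S$ and have parameter $\Pi_{j,K}\otimes\chi^{\pm1}$.

Let $G_r=U(r,r)$. By a form of \emph{weight $k$} on $G_r$ we mean a holomorphic form with values in $\cP(K^r)\otimes(\det\otimes\det)^{2+k}$. It has Fourier coefficients $a(T,g)\in\cP(K^r)$, for Hermitian $T\ge0$ and $g\in G_r(\A_f^p)$. Its norm is the supremum of $|a(T,g)(\xi)|$ over all $T,g$ and all $\Zb$-points $\xi$. Both norms are invariant under translation by adeles away from $p$.

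We use the Weil representation $\omega$ with trivial splitting characters. Let $\Phi$ be a Schwartz function on $W^r(\Q_S)$, extended by the characteristic function of the standard lattice at all other primes, including $p$. The theta lift $\Theta_r(\Phi,\eta)$ has weight $0$ and Fourier coefficients
\begin{equation}\label{e:theta}a(T,g)(\xi)=\int_{H(\Q)\bs H(\A_f)}\ \sum_{x\in W^r,\ (x,x)=T}(\omega(g)\Phi)(h^{-1}x)\;\eta(h)(x\xi)\,dh .\end{equation}
By \emph{bounded data} we mean a finite sum of tensors $\Phi\otimes\eta_j$, with $\Phi$ fixed and $\eta_j$ bounded of fixed level. We say that $\Theta_r$ is \emph{null} on $\tau^\pm$ if it sends all bounded data to null sequences.

\subsection{Some useful properties}

\begin{lemma}\label{l:tower}
\begin{enumerate}
\item $\Theta_r$ sends bounded data to bounded sequences.
\item If $\Theta_{r-1}$ is null, then for bounded data the coefficients of $\Theta_r$ with $\det T=0$ tend to $0$, uniformly in $T$ and $g$.
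\item $\Theta_4$ is not null.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The integral is a finite sum with fixed weights, and $G_r(\A_f^p)$ preserves the $p$-integrality of Schwartz functions.

(2) Using a matrix in $GL_r(K)$ that is invertible at $p$, we may suppose that the last row of $T$ is zero. Then $x_r=0$, since $W$ is definite. So~\eqref{e:theta} is a coefficient of $\Theta_{r-1}$, for the restriction of $\omega(g)\Phi$ to $x_r=0$. By the Iwasawa decomposition, these restrictions are unit multiples of translates of finitely many Schwartz functions.

(3) Take $\eta_j$ of norm one and fixed level. By weak approximation its norm is attained at some $h_j\in H(\A_f^p)$. Let $\Phi$ be the characteristic function of a small neighborhood of the identity matrix. Take $T=1$, and let $g$ be the Levi element with matrix $h_j$. The solutions of $(x,x)=1$ form one free $H(\Q)$-orbit. So $a(1,g)$ is a unit times a fixed volume times $\eta_j(h_j)$.
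\end{proof}

\subsection{The Hecke operators at $p$}
Put $e_0=0$, $e_1=2a$, and $e_i=2a+2b$ for $i\ge2$. Two self-dual lattices in $W_p$ are \emph{$m$-neighbors} if the quotient of either by their intersection is $\F_{p^2}^m$. For $m=1,2$, let $\mathsf T_m$ be $p^{e_m}$ times the sum over $m$-neighbors. Its eigenvalue $\lambda_m$ on $\tau_j^\pm$ is a unit. Indeed, ordinarity gives Satake parameters $z_1,z_2$ of valuations $-2a-3$ and $-2b-1$, and the dominant terms of $\lambda_1$ and $\lambda_2$ are $p^{e_1+3}z_1$ and $p^{e_2+4}z_1z_2$.

On forms on $G_r$ of Siegel parahoric level at $p$ we have normalized operators $\sU_1,\dots,\sU_r$. In every weight $k$, and for $T$ integral at $p$, they are given by
$$a(T,g;\sU_if)(\xi)=p^{e_i}\sum_\gamma a(\gamma^*T\gamma,\,m(\gamma)^{-1}g;f)(\gamma^{-1}\xi).$$
Here $\gamma$ runs over triangular bases of the lattices in $\cO_K^r$ with quotient $\F_{p^2}^i$, and $m(\gamma)$ is the corresponding Levi element. These operators do not increase norms.

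\begin{lemma}\label{l:Up}
Let $f_j$ be the image of bounded data under $\Theta_r$, and $m=\min(i,2)$. Then
$$\sU_if_j-\genfrac{[}{]}{0pt}{}{r-m}{i-m}\lambda_mf_j\to0,$$
where the bracket is the Gaussian binomial coefficient for $\F_{p^2}$.
\end{lemma}

\begin{proof}
In~\eqref{e:theta}, put $\cL=h_p\cO_{K,p}^4$. The condition at $p$ is $x\subset\cL$. Both $\sU_if_j$ and $\lambda_mf_j=\Theta_r(\Phi,\mathsf T_m\eta)$ are given by the same formula with $p^{e_m}\eta(h)(x\xi)$ in place of $\eta(h)(x\xi)$, where now $px\subset\cL$ and each term has a multiplicity. In the first case the multiplicity is the number of $\gamma$ with $x\gamma\subset\cL$. In the second it is the number of $m$-neighbors of $\cL$ containing $x$.

Let $s$ be the rank of $x$ in $p^{-1}\cL/\cL$. As $T$ is integral, $px$ spans an isotropic subspace of $\cL/p\cL$, so $s\le2$. If $s>m$, both multiplicities vanish. If $s<m$, the term is $O(p^{2b})$, because $p^{e_s}\eta(h)(x\xi)$ is bounded. If $s=m$, the first multiplicity is the Gaussian coefficient. The second is $1$, since the only $m$-neighbor containing $x$ is spanned by $x$ and $\{y\in\cL:(y,x)\text{ is integral}\}$.
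\end{proof}

\subsection{The lift to $U(2,2)$}
As $b>0$, we have $\cP(K)=0$ and $\Theta_1=0$. So $\Theta_2$ maps $\tau_j^\pm$ into the space $\sigma_j^\pm$ of all cusp forms of weight $0$ on $G_2$, spherical outside $S$, with the corresponding parameter.

\begin{lemma}\label{l:irr}
Each of $\lim\tau_j^\pm$ and $\lim\sigma_j^\pm$ is the direct sum of the members of a tempered $L$-packet of $H(\Q_S)\simeq G_2(\Q_S)$. It is irreducible under this group together with the rational similitudes whose multiplier is an inert prime of $S$.
\end{lemma}

\begin{proof}
By multiplicity one and Lemma~\ref{l:local}, the constituents of the limit are the members of the packet of $\phi_S\otimes\chi^{\pm1}$, each occurring once. At a split prime the packet is a singleton. At a non-split prime the parameter is a sum of unramified twists of $\chi_\ell^{\pm1}$. None of these is conjugate symplectic if $\ell$ ramifies, and only one such twist is if $\ell$ is inert. So the packet is a singleton, or $\ell$ is inert and it has two members. In that case they are generic for different Whittaker data, and a similitude of multiplier $\ell$ exchanges them.

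Both $W$ and the split space have rational similitudes of multiplier $\ell$ that are invertible over $\Z[1/\ell]$. For $W$, use a quaternion of norm $\ell$. Conjugation by them acts isometrically on our spaces, and does not change the local classes at primes other than $\ell$. So the constituents are permuted transitively, and the socle is everything.
\end{proof}

At each $\ell\in S$, every member of this packet has a non-zero local lift to $G_2(\Q_\ell)$. For split $\ell$ this is automatic. Otherwise the parameter has the form $\phi_0\oplus\phi_0^{c\vee}$, so its root number is $1$, and both spaces are split~\cite[Theorem 4.1]{GI2}.

\begin{proposition}\label{p:null} $\Theta_2$ is null on $\tau^+$ or on $\tau^-$.\end{proposition}

\begin{proof}
Define a character $\nu$ of the norm one ideles by $\nu(z/\bar z)=\Lambda\chi^{-1}(z)$. Let $\Theta_2^\nu$ be the map that twists $\eta\in\tau_j^\pm$ by $\nu^{\pm1}\circ\det$, applies $\Theta_2$, and twists the result back into $\sigma_j^\pm$. It sends bounded data to bounded sequences.

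Let $[f,f']$ be the Petersson product of $f$ with the holomorphic form obtained from $f'$ by complex conjugation. This is a perfect bilinear pairing between $\sigma_j^+$ and $\sigma_j^-$. The Rallis inner product formula~\cite{Li,Ich} gives
\begin{equation}\label{e:rallis}[\Theta_2z,\Theta_2z']=c_jL_j(\chi)Z_1(z,z'),\qquad[\Theta_2^\nu z,\Theta_2^\nu z']=c_jL_j(\Lambda)Z_\nu(z,z'),\end{equation}
where
$$Z_\nu(\Phi\otimes\eta,\Phi'\otimes\eta')=\int_{H(\Q_S)}\langle\omega(h)\Phi,\Phi'\rangle\,\langle h\eta,\eta'\rangle\,\nu(\det h)\,dh .$$
The constant $c_j$ is the same in both formulas because $\nu$ is trivial at $p$ and $\infty$. We scale the pairing $\langle\eta,\eta'\rangle$ to have norm one at some fixed level. By the irreducibility in Lemma~\ref{l:irr}, it then tends to a perfect pairing at every level.

For fixed $\Phi,\Phi'$ and a fixed level, $Z_\nu$ is the matrix coefficient of a regular rational expression. To see this, use the Cartan decomposition and a model of $\omega$ in which the maximal split torus acts linearly. The positive cone breaks into finitely many translated simplicial cones. On each of them the coefficient of $\omega$ is a constant times a character, and the Hecke operators multiply as in Lemma~\ref{l:A}. The resulting geometric series converge on tempered representations: the coefficient of $\omega$ decays with exponent $2$ in each coordinate, while the exponents of the square root of the modulus character are $\pm\frac32$ and $\pm\frac12$.

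It follows that $Z_1$ and $Z_\nu$ are bounded on bounded data, and tend to the zeta integrals of the limit packet. These are non-zero because the local lifts are~\cite[Proposition 16.1]{GI1}. Choose bounded data $y,y'$ with $\lim Z_\nu(y,y')\neq0$.

Suppose now that $\Theta_2$ is null on neither space. By~\eqref{e:theta}, the image of its limit is stable under the similitudes. By Lemma~\ref{l:irr} this image is all of $\lim\sigma_j^\pm$. Lifting a basis at a fixed level, we find bounded data $z,z'$ with $\Theta_2z=\Theta_2^\nu y$ and $\Theta_2z'=\Theta_2^\nu y'$ for almost all $j$. Also $c_j\ne0$, since $[\ ,\ ]$ is perfect. Then~\eqref{e:rallis} gives
$$Z_\nu(y,y')=\frac{L_j(\chi)}{L_j(\Lambda)}\,Z_1(z,z').$$
The right side tends to $0$ by Proposition~\ref{p:ratio}, which is a contradiction.
\end{proof}

\emph{Henceforth, $\tau_j$ denotes a space on which $\Theta_2$ is null, and $r$ is the least integer $\ge3$ for which $\Theta_r$ is not null on it.} By Lemma~\ref{l:tower}, $r$ is $3$ or $4$.

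\section{Congruences with cusp forms}\label{s:cusp}

\subsection{Controlling the monodromy}
The image of the limit of $\Theta_r$ is a non-zero quotient of the full local theta lift of $\lim\tau_j$. By Howe duality, it has an irreducible quotient $J=\otimes_{\ell\in S}J_\ell$ that is the local lift of a member of the packet. That member already lifts to $G_2$. So the parameter of $J_\ell$ is
$$(\phi_\ell\otimes\chi_\ell^{\pm1})\oplus|\cdot|^{r-\frac52}\oplus|\cdot|^{r-\frac72}\oplus\dots\oplus|\cdot|^{\frac52-r},$$
by~\cite{Min} for split $\ell$ and by~\cite[Theorem 4.3]{AG} otherwise.

Fix a neat $U=\prod U_\ell\subset G_r(\Q_S)$ with $J^U\ne0$. Consider the representations of $G_r(\Q_\ell)$ induced from essentially discrete series whose parameter has monodromy of rank greater than $t_\ell$. Let $I_\ell\subset\cH(U_\ell)$ be their common annihilator, and $I=\otimes I_\ell$.

\begin{lemma}\label{l:I} $IJ^U\neq0$.\end{lemma}

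\begin{proof}
Only finitely many families of unramified twists have $U_\ell$-fixed vectors, and each is finite over the Bernstein center. So if $I_\ell$ kills $J_\ell^{U_\ell}$, then $J_\ell$ is a subquotient of one of these induced representations. Let $\phi'$ be its parameter and $m_1,m_2,\dots$ the sizes of its Jordan blocks.

For any parameter, let $E$ be the sum of the squares of the real exponents of its indecomposable summands, counted with their dimensions. The number $E+\sum(m_i^3-m_i)/12$ depends only on the semisimplification. It is therefore the same for $\phi'$ and for $J_\ell$. By the Langlands classification~\cite[XI.2.13]{BW}, $E(J_\ell)\le E(\phi')$. Hence $\sum(m_i^3-m_i)\le6t_\ell$. As $m^3-m\ge6(m-1)$, the monodromy of $\phi'$ has rank $\sum(m_i-1)\le t_\ell$, contrary to its choice.
\end{proof}

\subsection{Lifting to cusp forms}

\begin{proposition}\label{p:lift}
There are lifts $f_j$ of bounded data, not tending to $0$, and cusp forms $f'_j$ on $G_r$ of level $U$ and weight $k_j$, such that:
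\begin{enumerate}
\item $k_j$ is a positive multiple of $(p^2-1)p^j$,
\item $f'_j$ lies in the image of $I$,
\item the Fourier coefficients of $f_j-f_j'$ tend to $0$ uniformly.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:I} there are $h\in I$ and integral lifts $f_j^0$ of bounded data, of level $U$, such that $f_j=hf_j^0$ is not null. By Lemma~\ref{l:tower}, the singular coefficients of $f_j^0$ are divisible by $p^{n_j}$ at every cusp, where $n_j\to\infty$.

The level is prime to $p$, and the Shimura variety has good reduction at $p$. By the $q$-expansion principle, $f_j^0$ modulo $p^{n_j}$ is a section of the subcanonical extension of the automorphic bundle. This extension has no higher direct images on the minimal compactification~\cite[Theorem 3.9]{Lan}. Its direct image therefore commutes with reduction modulo $p^{n_j}$.

Multiply the section by a power of the Hasse invariant whose expansions are $1$ modulo $p^{n_j}$. The Hodge line bundle is ample on the minimal compactification. So if the power is large, the product lifts to a cusp form in characteristic zero. Applying $h$ to it gives $f_j'$.
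\end{proof}

\subsection{The Galois representations}\label{s:gal}
Put $k=k_j$ and define $n_1>\dots>n_{2r}$ by
$$n_1=a+2+k,\quad n_2=b+1+k,\quad n_3=k,\quad n_4=k-1\ \ (\text{if }r=4),\quad n_{2r+1-i}=1-n_i .$$
Let $y$ be a system of eigenvalues, for the $\sU_i$ and the operators outside $S\cup\{p\}$, in the module generated by $f_j'$. It comes from a representation unramified at $p$. It has a semisimple Galois representation $\rho_y$ of $\Gamma_K$ of dimension $2r$, crystalline at $p$, with the Hodge--Tate weights of $\oplus\,\ep^{n_i}$. The Satake transform gives
\begin{equation}\label{e:satake}\sU_i=\sum_{\#\Sigma=i}p^{2(n_1+\dots+n_i-\sum_{m\in\Sigma}n_m)}\prod_{m\in\Sigma}u_m\qquad(\Sigma\subset\{1,\dots,r\}),\end{equation}
where the $p^{-2n_m}u_m$ are crystalline Frobenius eigenvalues, one from each dual pair.

Suppose that the eigenvalues of the $\sU_i$ are units. Then so are the $u_m$, suitably ordered. By weak admissibility, $\rho_y|_{\Gamma_{K_p}}$ has a stable flag with graded pieces $\chi_1,\dots,\chi_{2r}$, starting from the subobject. For $i\le r$, the character $\chi_i\ep^{-n_i}$ is unramified with Frobenius eigenvalue $u_i$, and $\chi_{2r+1-i}=\ep\chi_i^{-1}$. Thus
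\begin{equation}\label{e:flag}\big(\rho_y(g_1)-\chi_1(g_1)\big)\cdots\big(\rho_y(g_{2r})-\chi_{2r}(g_{2r})\big)=0\qquad(g_i\in\Gamma_{K_p}).\end{equation}

\begin{lemma}\label{l:y} Let $y$ be ordinary as above, with $j$ large.
\begin{enumerate}
\item $\rho_y$ has no one-dimensional summand.
\item If the parameter of $y$ is not generic, then $\chi_3$ and $\chi_{2r-2}$ occur in different irreducible summands.
\item If it is generic and $v\mid\ell\in S$, then $\rho_y(\sigma)-1$ has rank at most $t_\ell$ for all $\sigma$ in an open subgroup of inertia at $v$ that does not depend on $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Such a summand restricts to some $\chi_i$, so it has weight $-2n_i$, and $|n_i|\ge k-2$. But the weights of the summands of an Arthur parameter are bounded.

(2) A factor $\Pi[m]$ with $m>1$ requires consecutive integers among the $n_i$. The only such pairs are $(n_3,n_4)$ and $(n_5,n_6)$, when $r=4$. By (1), the factor contributes $\rho'\oplus\rho'\ep^{-1}$ with $\rho'$ of dimension two. Then $\chi_3$ occurs in $\rho'$ and $\chi_6$ in $\rho'\ep^{-1}$.

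(3) The component at $\ell$ is tempered and is not killed by $I_\ell$. So its monodromy has rank at most $t_\ell$. Only finitely many inertial types occur at level $U$.
\end{proof}

\begin{proposition}\label{p:R}
There is a reduced complete Noetherian local $\cO$-algebra $R$ with a continuous pseudocharacter $\tr:\Gamma_K\to R$ of dimension $2r$, unramified outside $S\cup\{p\}$, and characters $\chi_i:\Gamma_{K_p}\to R^\times$, such that:
\begin{enumerate}
\item a Zariski dense set of points of $R$ comes from systems $y$ as in Lemma~\ref{l:y},
\item at some $\Qb$-point $x$ of $R$, $\tr$ is the trace of
$$\rho_x=(V\otimes\chi^{\pm1})\oplus\bigoplus_{i=3-r}^{r-2}\ep^i,$$
and there $\chi_3=1$, $\chi_{2r-2}=\ep$, and $\chi_1,\chi_2$ are the constituents of $V^+$.
\end{enumerate}
\end{proposition}

\begin{proof}
Outside $S\cup\{p\}$, the form $f_j$ is an eigenform. By the unramified theta correspondence, its eigenvalues are those of $\rho_x$ with $\rho_j$ in place of $V$. Let $\T'_j$ be the $\cO$-algebra generated by these operators and the $\sU_i$, acting on the module generated by $f_j'$. The norms of the $f_j$ are bounded below. So Lemma~\ref{l:Up} and Proposition~\ref{p:lift} give homomorphisms $\T_j'\to\Zb/p^{m_j}$ with $m_j\to\infty$. They send each $\sU_i$ to the unit in Lemma~\ref{l:Up}.

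Replace $\T'_j$ by the corresponding local factor. It is reduced, because an ordinary eigensystem occurs only once in the Jacquet module at $p$. By Hensel's lemma applied to~\eqref{e:satake}, the $u_m$ lie in $\T'_j$. So $\T_j'$ receives a map from the universal ring $R^u$ classifying determinants of $\Gamma_K$ unramified outside $S\cup\{p\}$, together with $2r$ characters of $\Gamma_{K_p}$, with the given reductions. These reductions are the same for almost all $j$, and $R^u$ is Noetherian~\cite{Che}.

Let $R$ be the image of $R^u$ in $\prod_j\T_j'$. Then (1) holds. The maps $R\to\Zb/p^{m_j}$ tend to a point $x$, at which $\tr$ is the trace of $\rho_x$ and the $\chi_i$ are the constituents of $\rho_x|_{\Gamma_{K_p}}$.

In the limit, \eqref{e:satake} and Lemma~\ref{l:Up} give $u_1u_2=\lambda_2$. For $r=3$ they give $u_3=1$. For $r=4$ they give $u_3+p^2u_4=1+p^2$ and $u_3u_4=1$, so again the unit $u_3$ is $1$. Since $n_3\to0$, we have $\chi_3=1$ and $\chi_{2r-2}=\ep$ at $x$. Since $n_1,n_2\to1$, the characters $\chi_1,\chi_2$ are the two remaining constituents on which inertia acts by $\ep$.
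\end{proof}

\section{Construction of the Selmer class}\label{s:selmer}

\subsection{A non-split extension}
Let $\mathcal R$ be the local ring at $x$ of an irreducible component of $\mathrm{Spec}\,R$. The points $y$ on this component are dense in it. Let $\rho$ be the semisimple representation with trace $\tr$, over a finite extension $E$ of the fraction field of $\mathcal R$ over which its summands are absolutely irreducible. The trace form on the image of the group algebra is non-degenerate. So~\eqref{e:flag} holds for $\rho$, and the image $\mathcal A$ of $\mathcal R[\Gamma_K]$ is a finite $\mathcal R$-module.

Choose $g_0\in\Gamma_{K_p}$ on which two of the characters $\chi_{i,x}$ take different values whenever their ratio has infinite order. By the Weil bounds, $\chi_3(g_0)$ and $\chi_{2r-2}(g_0)$ are simple eigenvalues at $x$. Let $e,e'\in\mathcal A$ be the corresponding idempotents. They have rank one.

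Let $\rho_1$ be the irreducible summand of $\rho$ on which $e\neq0$. If $\rho_1$ were a character, we would have $\tr(egeg')=\tr(egg')$ for all $g,g'$. This identity would specialize to a point $y$, contradicting Lemma~\ref{l:y}(1). So $\dim\rho_1>1$, and in particular $\mathcal R$ is not a field.

Choose a discrete valuation ring of $E$ that dominates $\mathcal R$. Consider the lattice in $\rho_1$ generated by a vector $v=ev$. Its reduction is generated by $v$, and the constituents of this reduction are among those of $\rho_x$. Among these, $e$ is non-zero only on the trivial character, which occurs once. So the trivial character is the unique simple quotient, and the reduction has a non-split quotient
\begin{equation}\label{e:ext}0\to Y\to\mathcal E\to1\to0,\qquad Y\in\{V\otimes\chi^{\pm1},\ \ep,\ \ep^{-1},\ \ep^2\}.\end{equation}
The cocycle is linear on the finite-dimensional algebra $\mathcal A/\mathfrak m_{\mathcal R}\mathcal A$. It is therefore a linear combination, over the residue field, of continuous cocycles with $p$-adic coefficients; see~\cite[\S1.5]{BC}. All the conditions below are linear, so we may treat its class $c\ne0$ as an element of $H^1(K,Y)$. It is unramified outside $S\cup\{p\}$.

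\begin{lemma}\label{l:atp}
Put $Y^+=V^+$ if $Y=V\otimes\chi^{\pm1}$, and $Y^+=0$ otherwise. Then $c$ maps to $0$ in $H^1(K_p,Y/Y^+)$.
\end{lemma}

\begin{proof}
The image of $v$ in $\mathcal E/Y^+$ is fixed by $g_0$. Apply~\eqref{e:flag} to it, with $g_3=g$ arbitrary and all other $g_i=g_0$. The factors with $i>3$ multiply $v$ by non-zero scalars. The factors with $i<3$ are invertible on $\mathcal E/Y^+$, by Proposition~\ref{p:R}(2). Hence $(g-1)v=0$.
\end{proof}

\subsection{The converse theorem over $K$}

\begin{theorem}\label{t:K}
Let $p$ be any prime, and assume \textup{(A1)--(A3)} and \textup{(K1)--(K3)}. If $\chi$ is a ring class character of conductor prime to $p$ and $L(A/K,\chi,1)=0$, then $H^1_f(K,V\otimes\chi)\neq0$.
\end{theorem}

\begin{proof}
We rule out the three characters in~\eqref{e:ext}. In each case $c$ is trivial at $p$, by Lemma~\ref{l:atp}.

The case $Y=\ep^2$ contradicts (K3).

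If $Y=\ep^{-1}$, then $c$ is trivial at every place, since $H^1(K_v,\Q_p(-1))=0$ for $v\nmid p$. By Poitou--Tate duality, the space of such classes is dual to a subspace of $H^2(\cO_K[1/Sp],\Q_p(2))$. This group is zero~\cite{Sou}.

Let $Y=\ep$. Then $e'\neq0$ on $\rho_1$, so $\tr(ege'g')\ne0$ for some $g,g'$. By Lemma~\ref{l:y}(2), the non-generic points $y$ are not dense in our component, and so the generic ones are. For $\sigma$ as in Lemma~\ref{l:y}(3), the trace of $\wedge^{t_\ell+1}\big(z(\sigma-1)\big)$ then vanishes on $\rho$ for every $z$ in the group algebra. As $\rho$ is semisimple, $\rho(\sigma)-1$ has rank at most $t_\ell$. The same holds on the reduction of any lattice.

Some such reduction has a filtration in which $\mathcal E$ and $V\otimes\chi^{\pm1}$ are separate graded pieces. If $\sigma$ has non-zero image in the tame quotient $\Z_p(1)$, then $\sigma-1$ already has rank $t_\ell$ on $V\otimes\chi^{\pm1}$. So $\sigma$ acts trivially on $\mathcal E$, and $c$ is unramified outside $p$. By Kummer theory $c$ is a multiple of the class of $p$, because $p$ is inert and $\cO_K^\times$ is finite. That class is not trivial at $p$, so $c=0$, a contradiction.

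Therefore $Y=V\otimes\chi^{\pm1}$. By Lemma~\ref{l:atp}, $c$ comes from $H^1(K_p,V^+)$, whose image is $H^1_f(K_p,V)$ since $A$ is ordinary. At $v\nmid p$ we have $H^1(K_v,Y)=0$. So $c$ is a non-zero element of $H^1_f(K,V\otimes\chi^{\pm1})$.
\end{proof}

\section{The conjectures of Birch--Swinnerton-Dyer and Goldfeld}\label{s:main}

In this section $p=2$, and $A$ is the Jacobian of $y^2=f(x)$, where $f$ is a quintic with Galois group $A_5$ or $S_5$. We assume (A1) and (A2). Then $\mathrm{End}(A_{\overline\Q})=\Z$ by~\cite{Zar}. The module $A[2]$ is absolutely irreducible and projective for $A_5$, and a $5$-cycle acts on it with distinct eigenvalues. So (A3) holds.

\subsection{An auxiliary field}

\begin{lemma}\label{l:K3}
If $2$ is inert in $K$ and the class group of $K$ has no element of order $8$, then \textup{(K3)} holds.
\end{lemma}

\begin{proof}
Represent a non-zero class in the kernel by a cocycle that vanishes on the decomposition group at $2$. Scale it to take values in $\Z_2$ but not in $2\Z_2$. It vanishes on the other inertia groups, as $H^1(K_v,\Q_2(2))=0$ for $v\nmid2$. Since $\ep^2\equiv1\pmod 8$, its reduction is an unramified surjective homomorphism $\Gamma_K\to\Z/8$.
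\end{proof}

\begin{proposition}\label{p:field} There is a field $K$ satisfying \textup{(K1)--(K3)}.\end{proposition}

\begin{proof}
At $\ell\mid N$, choose a vector of $\pi_\ell$ on which a Bessel functional for a split unimodular matrix is non-zero. At all other primes take the spherical vector. At $2$, the Bessel functional for an inert unimodular matrix is non-zero on it~\cite{Sug}. Integration over large compact subgroups of $\sN(\Q_\ell)$, $\ell\mid2N$, against the corresponding characters does not kill this vector. It keeps only the Fourier coefficients close to the chosen matrices.

So some classical form $F$ in $\pi$, of level dividing a power of $N$, has $a(T)\neq0$ for a half-integral $T$ whose discriminant $-D$ satisfies
\begin{equation}\label{e:D}-D\equiv5\!\!\pmod8,\qquad -D\text{ is a non-zero square modulo every }\ell\mid N.\end{equation}
By Sugano's formula~\cite{Sug}, a non-zero spherical Bessel function is non-zero on some primitive matrix. Applying this at the primes dividing the content, we may take $T$ primitive. After translating $F$ by $SL_2(\Z)$, we may suppose that the lower right entry $m$ of $T$ is prime to $D$.

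Keep $m$ and the off-diagonal entry of $T$ fixed, and let the upper left entry vary in its class modulo $2N$. By the theta decomposition of the $m$-th Fourier--Jacobi coefficient, the resulting numbers $a(T)$, indexed by $4\det T$, are the coefficients of a non-zero form $h=\sum c(n)e^{2\pi inz}$ of weight $\frac32$. Its level $M$ divides a power of $2mN$. Every $n$ with $c(n)\ne0$ is congruent to $D$ modulo $8mN$. So it is prime to $M$ and satisfies~\eqref{e:D}.

Scale $h$ so that its coefficients are $2$-integral and some $c(n)$ is a unit. Modulo $2$, $h$ is congruent to the weight two form $h\cdot\sum_{k\in\Z}e^{2\pi ik^2z}$. For primes $q\nmid M$, the Hecke and diamond operators at $q$ on weight two forms modulo $2$ depend only on the Frobenius class of $q$ in a fixed number field unramified outside $2M$~\cite{Ser1}. Let $q_1,\dots,q_s$ be the primes dividing $n$ to an odd power. We have $s\ge1$, since $n\equiv3\pmod 8$. Then $c(n)$ remains a unit if we replace $q_s$ by any new prime in the same class. By Chebotarev's theorem, we can do this while prescribing the symbols $(q_i/q_s)$ for $i<s$.

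Put $K=\Q(\sqrt{-n})$. It satisfies (K1). The non-zero coefficient $c(n)$ gives $B_\Lambda\neq0$ for some $\Lambda$ of odd conductor. So (K2) follows from Theorem~\ref{t:FM}.

By R\'edei's theorem, the $4$-rank of the class group is $s-1-\mathrm{rank}\,(r_{ik})$. Here $(r_{ik})$ is the matrix over $\F_2$ with $(-1)^{r_{ik}}=(q_i/q_k)$ for $i\neq k$ and with rows summing to zero. Our freedom in the last column lets us prescribe the diagonal of the upper left $(s-1)\times(s-1)$ block without changing its other entries. Choosing the diagonal entries one at a time, we make all its leading minors non-zero. Then the $4$-rank is $0$, and Lemma~\ref{l:K3} gives (K3).
\end{proof}

\subsection{Selmer groups of quadratic twists}
Let $\chi_d$ be the character of $\Q(\sqrt d)$. Two fundamental discriminants prime to $2N$ are of the same \emph{type} if their characters agree at every $\ell\mid N$.

\begin{lemma}\label{l:parity}
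The parity of $\dim\Sel_2(A_d/\Q)$ depends only on the type of $d$. It changes if $\chi_d(\ell)$ is changed at one prime $\ell$ dividing $N$ exactly once.
\end{lemma}

\begin{proof}
Let $\delta_v$ be the $\F_2$-dimension of the cokernel of the norm map $A(\Q_v(\sqrt d))\to A(\Q_v)$, and $\Delta$ the discriminant of $f$. Since $f$ has odd degree, the parities for $A$ and $A_d$ differ by $\sum_v\delta_v$; see~\cite{Yu} and~\cite[\S10]{Mor}. By the product formula, the corresponding sign is $\prod_v\kappa_v$, where $\kappa_v=(-1)^{\delta_v}\chi_{d,v}(\Delta)$.

At a good prime unramified in $\Q(\sqrt d)$, we have $\delta_v=0$~\cite{Maz}, and $\Delta$ has even valuation. For $v=2$ this is because $\Q_2^{\mathrm{ur}}(A[2])$ is generated by square roots of units. At a good odd ramified prime $\delta_v=\dim A(\Q_v)[2]$, and at a ramified real place $\delta_v=\dim A(\R)[2]-2$. In both cases $(-1)^{\delta_v}$ is the sign of Frobenius on the roots of $f$, which is $\chi_{d,v}(\Delta)$. So $\kappa_v=1$ for $v\nmid N$.

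Let $\ell$ divide $N$ exactly once, with $\chi_d(\ell)=-1$. The component group at $\ell$ is cyclic. If its order is even, then $\delta_\ell=1$~\cite{Maz} and inertia acts trivially on $A[2]$. If its order is odd, then $\delta_\ell=0$ and inertia acts by a transposition, so $\Delta$ has odd valuation. In either case $\kappa_\ell=-1$.
\end{proof}

\begin{theorem}[Smith]\label{t:smith}
\begin{enumerate}
\item In a type of even parity, $\Sel_{2^\infty}(A_d/\Q)$ is finite for $100\%$ of the $d$.
\item In any type, $\Q(\sqrt d)$ satisfies \textup{(K3)} for $100\%$ of the negative $d\equiv5\pmod8$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both parts are cases of~\cite[Theorem 2.14]{Smi}, and we check its hypotheses.

For (1), take the module $A[2^\infty]$. It has alternating structure because $f$ has odd degree~\cite[\S3]{Smi}. It is potentially favored and uncofavored, with no extra automorphisms, because $A[2]$ is absolutely irreducible. It has no universal Selmer element because $H^1(\mathrm{Gal}(f),A[2])=0$. In even parity, the limiting corank is then $0$ with probability one.

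For (2), take $(\Q_2/\Z_2)(2)$ with zero local conditions. Its $4$-torsion has trivial action and that of its dual does not, so we are in the non-self-dual case. The other hypotheses are immediate, as the $2$-torsion is $\F_2$. Smith's invariant $u$ is $0$, because the twist has finite local invariants at every place, including $\infty$. So for $100\%$ of the $d$, no non-zero class in $H^1(\Q,\Q_2(2)\otimes\chi_d)$ is trivial at $2$. The same holds for $H^1(\Q,\Q_2(2))$ by the proof of Lemma~\ref{l:K3}.
\end{proof}

\subsection{The main result}

\begin{theorem}\label{t:main}
Let $A$ be the Jacobian of $y^2=f(x)$, where $f\in\Q[x]$ is a quintic with Galois group $A_5$ or $S_5$. Assume \textup{(A1)}, and assume \textup{(A2)} for $p=2$. Let $d$ run over the fundamental discriminants prime to $2N$, ordered by $|d|$.
\begin{enumerate}
\item If $\Sel_{2^\infty}(A/\Q)$ is finite, then $L(A,1)\neq0$.
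\item $L(A_d,1)\ne0$ for $100\%$ of the $d$ for which $\dim\Sel_2(A_d/\Q)$ is even.
\item If some prime divides $N$ exactly once, then $L(A_d,1)\neq0$ for $100\%$ of the $d$ with root number $+1$, and so for exactly half of all $d$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with (2). Let $K$ be given by Proposition~\ref{p:field}, and define $d'$ by $\chi_{d'}=\chi_d\chi_K$. Then $d'$ has the same type as $d$, and $d\mapsto d'$ preserves sets of density zero. The ring class character $\chi=\chi_d\circ N_{K/\Q}$ has odd conductor, and
$$L(A/K,\chi,1)=L(A_d,1)L(A_{d'},1),\qquad H^1_f(K,V\otimes\chi)=H^1_f(\Q,V\otimes\chi_d)\oplus H^1_f(\Q,V\otimes\chi_{d'}).$$
By Theorem~\ref{t:smith}(1), the right-hand Selmer groups vanish for $100\%$ of the $d$ in a type of even parity. Theorem~\ref{t:K} now gives (2).

Next we prove (3). The root number of $A_d$ is $\chi_d(N)$ times that of $A$. Pair the types by changing $\chi_d(\ell)$, where $\ell$ divides $N$ exactly once. The two types in a pair have opposite root numbers and, by Lemma~\ref{l:parity}, opposite parities. By (2), the type of even parity has root number $+1$. This proves (3).

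Finally, suppose that $\Sel_{2^\infty}(A/\Q)$ is finite. We have $A(\Q)[2]=0$, and the Cassels--Tate pairing is alternating because the curve has a rational point~\cite{PSt}. So the type of $d=1$ has even parity. By Theorem~\ref{t:smith}, it contains a negative $D\equiv5\pmod8$ such that $\Sel_{2^\infty}(A_D/\Q)$ is finite and $K=\Q(\sqrt D)$ satisfies (K3). This new field satisfies (K1). By (2), there is a $d$ of the same type with $L(A_d,1)L(A_{d'},1)\neq0$, so (K2) holds with $\Lambda=\chi_d\circ N_{K/\Q}$. Since $H^1_f(K,V)=0$, Theorem~\ref{t:K} with $\chi=1$ gives $L(A,1)L(A_D,1)\neq0$.
\end{proof}

\textbf{Remark.} In the situation of (3), for $100\%$ of the twists with root number $+1$, the analytic rank and the Mordell--Weil rank are both zero and the $2$-primary part of the Tate--Shafarevich group is finite.

\begin{thebibliography}{99}

\bibitem{Art} J.~Arthur. \emph{The endoscopic classification of representations}. Amer. Math. Soc., 2013.

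\bibitem{AG} H.~Atobe and W.~T. Gan. Local theta correspondence of tempered representations and Langlands parameters. \emph{Invent. Math.}, 210, 2017.

\bibitem{BC} J.~Bella\"iche and G.~Chenevier. Families of Galois representations and Selmer groups. \emph{Ast\'erisque}, 324, 2009.

\bibitem{BW} A.~Borel and N.~Wallach. \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}. Second edition, Amer. Math. Soc., 2000.

\bibitem{BCGP1} G.~Boxer, F.~Calegari, T.~Gee, and V.~Pilloni. Abelian surfaces over totally real fields are potentially modular. \emph{Publ. Math. IH\'ES}, 134, 2021.

\bibitem{BCGP2} G.~Boxer, F.~Calegari, T.~Gee, and V.~Pilloni. Modularity theorems for abelian surfaces. arXiv:2502.20645.

\bibitem{BP} G.~Boxer and V.~Pilloni. Higher Hida theory for Siegel modular forms. Preprint.

\bibitem{BFF} D.~Bump, S.~Friedberg, and M.~Furusawa. Explicit formulas for the Waldspurger and Bessel models. \emph{Israel J. Math.}, 102, 1997.

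\bibitem{BFH} D.~Bump, S.~Friedberg, and J.~Hoffstein. Sums of twisted $GL(3)$ automorphic $L$-functions. In \emph{Contributions to automorphic forms, geometry, and number theory}. Johns Hopkins Univ. Press, 2004.

\bibitem{BT1} A.~Burungale and Y.~Tian. A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem. arXiv:2611.11566.

\bibitem{BT2} A.~Burungale and Y.~Tian. Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI. arXiv:2612.09147.

\bibitem{Car} A.~Caraiani. Local-global compatibility and the action of monodromy on nearby cycles. \emph{Duke Math. J.}, 161, 2012; Monodromy and local-global compatibility for $l=p$. \emph{Algebra Number Theory}, 8, 2014.

\bibitem{CZ} R.~Chen and J.~Zou. Arthur's multiplicity formula for even orthogonal groups and unitary groups. arXiv:2103.07956.

\bibitem{Che} G.~Chenevier. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In \emph{Automorphic forms and Galois representations, Vol.~1}. Cambridge Univ. Press, 2014.

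\bibitem{Dia} F.~Diamond. The Taylor--Wiles construction and multiplicity one. \emph{Invent. Math.}, 128, 1997.

\bibitem{FM} M.~Furusawa and K.~Morimoto. On the Gross--Prasad conjecture with its refinement for $(SO(5),SO(2))$ and the generalized B\"ocherer conjecture. \emph{Compos. Math.}, 160, 2024. arXiv:2205.09503.

\bibitem{GI1} W.~T. Gan and A.~Ichino. Formal degrees and local theta correspondence. \emph{Invent. Math.}, 195, 2014.

\bibitem{GI2} W.~T. Gan and A.~Ichino. The Gross--Prasad conjecture and local theta correspondence. \emph{Invent. Math.}, 206, 2016.

\bibitem{GT} T.~Gee and O.~Ta\"ibi. Arthur's multiplicity formula for $GSp_4$ and restriction to $Sp_4$. \emph{J. \'Ec. polytech. Math.}, 6, 2019.

\bibitem{HY} M.-L. Hsieh and S.~Yamana. Bessel periods and anticyclotomic $p$-adic spinor $L$-functions. arXiv:1810.03231.

\bibitem{Ich} A.~Ichino. On the Siegel--Weil formula for unitary groups. \emph{Math. Z.}, 255, 2007.

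\bibitem{KV} M.~Kashiwara and M.~Vergne. On the Segal--Shale--Weil representations and harmonic polynomials. \emph{Invent. Math.}, 44, 1978.

\bibitem{Lan} K.-W. Lan. Higher Koecher's principle. \emph{Math. Res. Lett.}, 23, 2016.

\bibitem{Li} J.-S. Li. Non-vanishing theorems for the cohomology of certain arithmetic quotients. \emph{J. Reine Angew. Math.}, 428, 1992.

\bibitem{LZ} D.~Loeffler and S.~L. Zerbes. On the Birch--Swinnerton-Dyer conjecture for modular abelian surfaces. arXiv:2110.13102.

\bibitem{Maz} B.~Mazur. Rational points of abelian varieties with values in towers of number fields. \emph{Invent. Math.}, 18, 1972.

\bibitem{Min} A.~M\'inguez. Correspondance de Howe explicite: paires duales de type II. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 41, 2008.

\bibitem{Moe} C.~M{\oe}glin. Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques. \emph{Pacific J. Math.}, 233, 2007.

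\bibitem{Mok} C.~P. Mok. Endoscopic classification of representations of quasi-split unitary groups. \emph{Mem. Amer. Math. Soc.}, 235, 2015.

\bibitem{Mor} A.~Morgan. Quadratic twists of abelian varieties and disparity in Selmer ranks. \emph{Algebra Number Theory}, 13, 2019.

\bibitem{NT} J.~Newton and J.~A. Thorne. Adjoint Selmer groups of automorphic Galois representations of unitary type. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem{OS} K.~Ono and C.~Skinner. Non-vanishing of quadratic twists of modular $L$-functions. \emph{Invent. Math.}, 134, 1998.

\bibitem{OA1} OpenAI. The Selmer converse for elliptic curves at every prime. Preprint, 2026.

\bibitem{OA2} OpenAI. Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves. Preprint, 2026.

\bibitem{Pil1} V.~Pilloni. Sur la th\'eorie de Hida pour le groupe $GSp_{2g}$. \emph{Bull. Soc. Math. France}, 140, 2012.

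\bibitem{Pil2} V.~Pilloni. Modularit\'e, formes de Siegel et surfaces ab\'eliennes. \emph{J. Reine Angew. Math.}, 666, 2012.

\bibitem{PS} A.~Pitale and R.~Schmidt. Bessel models for lowest weight representations of $GSp(4,\R)$. \emph{Int. Math. Res. Not.}, 2009.

\bibitem{PSt} B.~Poonen and M.~Stoll. The Cassels--Tate pairing on polarized abelian varieties. \emph{Ann. of Math.}, 150, 1999.

\bibitem{RY} M.~Radziwi{\l}{\l} and L.~Yang. Non-vanishing of twists of $GL_4(\A_\Q)$ $L$-functions. arXiv:2304.09171.

\bibitem{RS} B.~Roberts and R.~Schmidt. Some results on Bessel functionals for $GSp(4)$. \emph{Doc. Math.}, 21, 2016.

\bibitem{Sah} A.~Saha. Pullbacks of Eisenstein series from $GU(3,3)$ and critical $L$-values for $GSp(4)\times GL(2)$. \emph{Pacific J. Math.}, 246, 2010.

\bibitem{Ser1} J.-P. Serre. Divisibilit\'e de certaines fonctions arithm\'etiques. \emph{Enseign. Math.}, 22, 1976.

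\bibitem{Ser2} J.-P. Serre. Lettre \`a Marie-France Vign\'eras. In \emph{{\OE}uvres IV}. Springer, 2000.

\bibitem{SU1} C.~Skinner and E.~Urban. Vanishing of $L$-functions and ranks of Selmer groups. In \emph{Proceedings of the ICM, Madrid}, 2006.

\bibitem{SU2} C.~Skinner and E.~Urban. The Iwasawa main conjectures for $GL_2$. \emph{Invent. Math.}, 195, 2014.

\bibitem{Smi} A.~Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II. \emph{J. Amer. Math. Soc.}, 39:453--514, 2026.

\bibitem{Sou} C.~Soul\'e. $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale. \emph{Invent. Math.}, 55, 1979.

\bibitem{Sug} T.~Sugano. On holomorphic cusp forms on quaternion unitary groups of degree $2$. \emph{J. Fac. Sci. Univ. Tokyo}, 31, 1985.

\bibitem{Yu} M.~Yu. Selmer ranks of twists of hyperelliptic curves and superelliptic curves. \emph{J. Number Theory}, 160, 2016.

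\bibitem{Zar} Yu.~G. Zarhin. Hyperelliptic Jacobians without complex multiplication. \emph{Math. Res. Lett.}, 7, 2000.

\end{thebibliography}

\end{document}
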